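\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Main Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\sC}{\mathscr C}
\newcommand{\sR}{\mathscr R}

\begin{document}
\title[Admissible representations of infinite length]{Finitely generated admissible mod $p$ representations of infinite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

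\begin{abstract}
Emerton conjectured that a finitely generated admissible smooth mod $p$ representation of a $p$-adic reductive group has finite length. We disprove this conjecture. Let $F\neq\Qp$ be an unramified extension of $\Qp$, with $p$ sufficiently large. We show that $\PGL_2(F)$ has an admissible representation of infinite length generated by one vector. The proof studies the relations of a supersingular representation on the Bruhat--Tits tree, and uses them to build an extension that is not locally of finite length. The same conclusion follows for every split reductive group over $F$ other than a torus.
\end{abstract}
\maketitle

\section{Introduction}

\noindent\textbf{Admissibility and finite length.}
A finitely generated admissible complex representation of a $p$-adic reductive group has finite length. For coefficients of characteristic $p$, the theory began with the work of Barthel and Livn\'e on $\GL_2$ in 1994~\cite{BL}. They isolated the supersingular representations, which Breuil classified for $\GL_2(\Qp)$~\cite{Br}. Emerton proved that finitely generated admissible mod $p$ representations of $\GL_2(\Qp)$ have finite length, and conjectured the same for every $p$-adic reductive group~\cite[\S2.3]{Em}; see also~\cite{AHHV}. Equivalently, every admissible representation should be a union of representations of finite length. This property underlies Pa\v sk\=unas's theory of blocks for $\GL_2(\Qp)$~\cite{Pa2}.

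\medskip
\noindent\textbf{The problem beyond $\Qp$.}
For $F\ne\Qp$ the supersingular representations of $\GL_2(F)$ are not classified. They occur in large families~\cite{BP}, and Schraen~\cite{Sc} and Wu~\cite{Wu} showed that they are not finitely presented. There are also irreducible representations that are not admissible~\cite{Le}. In the positive direction, Breuil, Herzig, Hu, Morra and Schraen proved finite length for certain representations occurring in the cohomology of Shimura curves~\cite{BHHMS2}. None of these results decides the conjecture.

\medskip
\noindent\textbf{The main theorem.}
We show that the conjecture fails already in rank one.

\begin{theorem*}
Let $F$ be an unramified extension of $\Qp$ of degree $d\ge2$, with $p$ sufficiently large, and let $k$ be a field of characteristic $p$. Then $\PGL_2(F)$ has an admissible smooth representation over $k$ that is generated by one vector and has infinite length.
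\end{theorem*}

Admissible representations are artinian, so this representation has a subrepresentation that is not finitely generated. The assumptions that $F$ is unramified and $p$ is large enter only once. They allow us to quote from~\cite{BHHMS1} the existence of one supersingular representation $\tau$ of Gelfand--Kirillov dimension $d$. The rest of the proof is local, and applies to every $F\ne\Qp$ for which such a $\tau$ exists (Theorem~\ref{main}).

\medskip
\noindent\textbf{Split reductive groups.}
Parabolic induction carries the example to $\GL_n(F)$ for all $n\ge2$, and to every split reductive group over $F$ that is not a torus. This is done in Section~7.

\medskip
\noindent\textbf{The proof.}
A finite generating subspace of $\tau$ has a translate at each vertex of the tree. The linear relations among the translates in a ball, modulo those coming from smaller balls, form a finite module $E_j$. The theorem of Schraen and Wu says that $E_j\ne0$ infinitely often. We prove the stronger statement that no open subgroup acts trivially on all the $E_j$. Otherwise the flux of a relation through an edge would lie in a space of polynomially growing dimension. A computation with elementary divisors, together with the vanishing of a transfer map for $d\ge2$, would then produce an ordinary vector in $\tau$.

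Next we form extensions of $\tau$ by an admissible representation $\Omega$ of infinite length that is injective on compact open subgroups. When the generators of $\tau$ are lifted to such an extension, each relation takes a value in $\Omega$, and these values can be changed by any homomorphism $E_j\to\Omega$. A theorem on two-sided ideals of Iwasawa algebras shows that the images of these homomorphisms span $\Omega$. Baire's theorem then gives an extension in which the lifts generate a subrepresentation of infinite length.

The fluxes are a form of Hu's canonical diagram~\cite{Hu}, and $\Omega$ is built by the method of Pa\v sk\=unas~\cite{Pa1,BP}. The statement about ideals is a case of a question of Ardakov and Brown~\cite{AB1}; for $\mathrm{SL}_2(\Zp)$ see~\cite{AWZ}. We know no reference for $F\neq\Qp$ and give a proof. It borrows from~\cite{AWZ,Ar} the use of conjugation by high $p$-th powers, of non-splitting primes, and of controlling subgroups.

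\medskip
\noindent\textbf{Organization of the paper.}
Section~2 fixes notation and constructs $\Omega$. Section~3 introduces the modules $E_j$ and bounds the fluxes. Section~4 treats supersingular representations. Section~5 proves the main theorem assuming the statement about ideals, which is proved in Section~6. Section~7 passes to split reductive groups.

\section{The tree and Iwasawa algebras}

This section collects the notation and standard facts that we need. Representations are smooth and over $\Fp$ unless stated otherwise.

\subsection{The group and its tree}
Let $F/\Qp$ have degree $d\ge2$, ramification index $e$, ring of integers $\mathscr O$ and uniformizer $\varpi$. Put $G=\PGL_2(F)$ and $K=\PGL_2(\mathscr O)$. For $s\ge2$ let $K_s$ be the image of $1+p^sM_2(\mathscr O)$; it is a uniform pro-$p$ group, normal in $K$. For $s\in\mathbb Z$ put
\[
U_s=\begin{pmatrix}1&p^s\mathscr O\\0&1\end{pmatrix},\qquad
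\varphi=\diag(p,1),\qquad\text{so that}\quad \varphi U_s\varphi^{-1}=U_{s+1}.
\]
Let $o$ be the vertex of the Bruhat--Tits tree fixed by $K$, and choose an edge at $o$. Let $z_j$ be $o$ for even $j$ and the midpoint of this edge for odd $j$. Let $G_j$ be the stabilizer of $z_j$, and put $I=G_0\cap G_1$. Then $G=G_0*_IG_1$~\cite{Se}.

\subsection{Iwasawa algebras}
For a compact $p$-adic Lie group $H$, let $C(H)$ be the space of locally constant functions $H\to\Fp$. It is an injective smooth representation of $H$. Its dual $\Lambda(H)=\Fp[[H]]$ is a noetherian ring whose ideals are closed. We write $\m_H$ for the augmentation ideal. A representation of $H$ is admissible if and only if it embeds in some $C(H)^a$, and admissibility passes to subquotients~\cite{Em}.

Suppose that $H$ is uniform, with ordered basis $g_1,\dots,g_D$. Then $\Lambda(H)$ is a local domain. Its elements are the power series in the ordered monomials $\prod_i(g_i-1)^{\alpha_i}$, and $\m_H^n$ consists of the series involving only $|\alpha|\ge n$. The graded ring is a polynomial ring, and $\m_H$ has the Artin--Rees property; see~\cite[Ch.~7]{DDMS} and~\cite{AB1}. We record two consequences. First, in an admissible representation the subspace killed by $\m_H^n$ has dimension $O(n^D)$. Second, for $H_l=H^{p^l}$,
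\begin{equation}\label{powers}
\m_H^{p^l(n+D)}\subset \m_{H_l}^n\Lambda(H)\subset\m_H^{p^ln}.
\end{equation}

\subsection{An injective representation}
\begin{lemma}\label{omega}
There is an admissible representation $\Omega$ of $G$ of infinite length such that $\Omega|_{G_i}\cong C(G_i)^{a_i}$ for $i=0,1$ and some integers $a_0,a_1$.
\end{lemma}

\begin{proof}
Choose a continuous homomorphism $F^\times\to\Zp$ that is surjective on $\mathscr O^\times$. Through it, $C(\Zp)$ is an admissible representation of the diagonal torus of infinite length. Its parabolic induction $\pi$ is admissible and has infinite length.

Choose $G_i$-embeddings $\pi\subset\Omega_i=C(G_i)^{a_i}$ with $a_0[G_0:I]=a_1[G_1:I]$. Then $\Omega_0|_I\cong\Omega_1|_I$. Each $\Omega_i|_I$ is the direct sum of an injective envelope of $\pi|_I$ and an injective complement. The two complements have isomorphic socles, so they are isomorphic. Hence there is an $I$-isomorphism $\Omega_0\cong\Omega_1$ that is the identity on $\pi$. It glues the two actions to an action of $G_0*_IG_1$ extending the action on $\pi$.
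\end{proof}

\section{Relations on the tree}

We now filter the relations of a representation by their radius. The aim is Proposition~\ref{poly}, which turns a bound on the level of the new relations into a bound on dimensions. Let $\tau$ be an admissible representation of $G$ generated by a finite-dimensional $K$-stable subspace $W$.

\subsection{New relations}
For a vertex $x=go$ put $W(x)=gW$. Let $\sC=\bigoplus_xW(x)$ be the compact induction of $W$, and let $\sR$ be the kernel of the sum map $\sC\to\tau$. Let $\sC_j$ be the sum of the $W(x)$ with $x$ at distance at most $j/2$ from $z_j$. Let $W_j$ be its image in $\tau$, and put $\sR_j=\sR\cap\sC_j$. These spaces are $G_j$-stable, increase with $j$, and vanish for $j=-1$. We have $W_0=W$ and $\sR_0=0$, and $W_{j+1}$ is the span of $G_{j+1}W_j$. For $j\ge0$ define the $G_{j+1}$-module of \emph{new relations}
\[
E_j=\ker\bigl(\Ind_I^{G_{j+1}}(W_j/W_{j-1})\longrightarrow W_{j+1}/W_{j-1}\bigr).
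\]
Splitting a sphere about $z_{j+1}$ according to the directions at $z_{j+1}$ gives
$\Ind_I^{G_{j+1}}(\sC_j/\sC_{j-1})\cong\sC_{j+1}/\sC_{j-1}$. The snake lemma therefore yields
\begin{equation}\label{snake}
E_j\cong\sR_{j+1}/\langle G_{j+1}\sR_j\rangle .
\end{equation}
We say that the relations have \emph{bounded level} if some $K_m$ acts trivially on every $E_j$.

\subsection{Fluxes}
For $r=(r_x)\in\sR$ and an oriented edge $(x,x')$, let $r(x,x')\in\tau$ be the sum of the $r_y$ over the vertices $y$ on the side of $x'$. This \emph{flux} satisfies $(gr)(gx,gx')=g\cdot r(x,x')$ and
\begin{equation}\label{kirchhoff}
r(x',x)=-r(x,x'),\qquad r(x,x')=r_{x'}+\sum_{x''\sim x',\ x''\ne x}r(x',x'').
\end{equation}

\begin{lemma}\label{flux}
Suppose that $K_m$ acts trivially on $W$ and on every $E_j$. For $x=go$ put $H(x)=gK_mg^{-1}$ and $\m(x)=\m_{H(x)}$. Then
\[
\m(x)^j\,r(x,x')=0
\]
for every $r\in\langle G\sR_j\rangle$ and every oriented edge $(x,x')$.
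\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Assume the assertion for $j$. By linearity and equivariance it suffices to treat $r\in\sR_{j+1}$. By~\eqref{snake},
\begin{equation}\label{old}
(h-1)r\in\langle G\sR_j\rangle\qquad(h\in H(o)).
\end{equation}
Let $(x,x')$ point away from $o$, and put $y=r(x,x')$. We show that both $\m(x)^{j+1}$ and $\m(x')^{j+1}$ kill $y$; by~\eqref{kirchhoff} this covers both orientations. The flux vanishes far from $o$, so we may use descending induction on the distance $n$ from $o$ to $x$. The second formula in~\eqref{kirchhoff} then shows that $\m(x')^{j+1}y=0$.

After conjugating by an element of $K$, which preserves~\eqref{old}, we may assume that $x=\diag(\varpi^n,1)o$ and $x'=\diag(\varpi^{n+1},1)o$. Write $H(x)=H^-H^+$, with $H^-$ lower unipotent and $H^+$ upper triangular. Then
\[
H^-\subset H(x'),\qquad H^+\subset H(o).
\]
Choose an ordered basis of $H(x)$ consisting of a basis of $H^-$ followed by a basis of $H^+$. Consider an ordered monomial of degree at least $j+1$. If it involves only $H^-$, it lies in $\m(x')^{j+1}$ and kills $y$. Otherwise it has the form $\mu(h-1)$ with $\mu\in\m(x)^j$ and $h\in H^+$. Since $h$ fixes the edge, $(h-1)y$ is the flux of $(h-1)r$ through $(x,x')$. It is killed by $\mu$, by~\eqref{old} and the assertion for $j$.
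\end{proof}

\subsection{One-sided spans}
Let $V_j\subset\tau$ be the span of $U_0\varphi^jW$. For a representation $V$ of $U_0$, let $\varphi^*V$ be obtained by transporting $V$ to $U_1=\varphi U_0\varphi^{-1}$ and inducing to $U_0$. The map $\sum_{u\in U_0/U_1}u\otimes y_u\mapsto\sum u\varphi y_u$ gives an exact sequence
\begin{equation}\label{step}
0\longrightarrow N_j\longrightarrow\varphi^*V_j\longrightarrow V_{j+1}\longrightarrow0 .
\end{equation}
We call a sequence of numbers \emph{polynomial} if it is bounded by a polynomial in $j$.

\begin{proposition}\label{poly}
If the relations have bounded level, then $\dim N_j$ is polynomial.
\end{proposition}

\begin{proof}
Choose $m$ as in Lemma~\ref{flux}, and let $\sum u\otimes y_u\in N_j$. Represent $u\varphi y_u$ by an element of $\sC$ supported on $u\varphi U_0\varphi^jo$. These vertices lie at distance $e(j+1)$ from $o$, in the branch starting at $u\varphi o$, and the branches are disjoint. The sum of the representatives is a relation in $\sR_{2e(j+1)}$. Its flux through the edge entering $u\varphi o$ is $u\varphi y_u$. By Lemma~\ref{flux}, $\m(o)^{2e(j+1)}$ kills $y_u$. Since $\tau$ is admissible, the $y_u$ lie in a space of polynomial dimension.
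\end{proof}

\section{Small supersingular representations}

In this section we show that the conclusion of Proposition~\ref{poly} fails for a supersingular representation of minimal growth. This is where $d\ge2$ is used.

\subsection{Definition and existence}
Let $\mathsf U$ be the operator $w\mapsto\sum_{u\in U_0/U_1}u\varphi w$ on $\tau^{U_0}$. We call $\tau$ \emph{small supersingular} if
\begin{itemize}
\item[(S1)] $\tau$ is admissible, finitely generated and infinite-dimensional;
\item[(S2)] $\mathsf U$ is locally nilpotent on $\tau^{U_0}$;
\item[(S3)] $\dim\tau^{K_s}=O(p^{ds})$.
\end{itemize}
For admissible $\tau$, condition (S2) says that the ordinary part of $\tau$ vanishes. By Emerton's adjunction formula~\cite{Em}, it holds for irreducible admissible supersingular representations.

\begin{theorem}[Breuil--Herzig--Hu--Morra--Schraen]\label{input}
Let $F$ be unramified and $p$ sufficiently large. Over some finite field of characteristic $p$, the group $\PGL_2(F)$ has an absolutely irreducible admissible supersingular representation $\tau$ with $\dim\tau^{K_s}=O(p^{ds})$.
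\end{theorem}

Here is how this is read off from the literature. Take an irreducible two-dimensional mod $p$ representation of the Galois group of $F$ that is generic in the sense of~\cite{BHHMS1}, and globalize it as in~\cite[Appendix~A]{GK}. By~\cite[Theorem~1.1]{BHHMS1}, the associated Hecke eigenspace is a nonzero admissible representation of $\GL_2(F)$ of Gelfand--Kirillov dimension $d$, which gives the bound. Its irreducible subrepresentations are supersingular because the local Galois representation is irreducible; see~\cite[\S19]{BP} and~\cite{BHHMS2}. If the weight parameters $r_0,\dots,r_{d-1}$ are chosen with even sum, the central character is a square after enlarging the coefficient field, and a twist removes it.

Regarded as a representation over $\Fp$, this $\tau$ is small supersingular.

\begin{theorem}\label{unbounded}
If $\tau$ is small supersingular, then its relations do not have bounded level.
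\end{theorem}

The proof occupies the rest of the section. Suppose the contrary. By Proposition~\ref{poly} we have $\dim N_j\le\delta_j$ for an increasing polynomial sequence of integers $\delta_j$. Fix $m$ such that $K_m$ fixes $W$, and arrange that $\delta_0\ge p^m$.

\subsection{Invariants}
\begin{lemma}\label{invariants}
There is a constant $C$ such that $\dim V_j^{U_\sigma}\le Cp^{d\sigma}$ whenever $p^\sigma\ge\delta_j$. In particular, $\dim V_j^{U_0}$ is polynomial.
\end{lemma}

\begin{proof}
By (S3) it suffices to show that $K_{\sigma+1}$ fixes $V_l^{U_\sigma}$ for $l\le j$. This holds for $l=0$. Let $l<j$ and $y\in V_{l+1}^{U_\sigma}$, and choose a lift $\tilde y=\sum u\otimes y_u\in\varphi^*V_l$. Since $\dim N_l\le p^\sigma$, the group $U_\sigma$ acts trivially on $N_l$. Hence $u\mapsto(u-1)\tilde y$ is a homomorphism $U_\sigma\to N_l$, and it vanishes on $U_{\sigma+1}$. Thus $y_u\in V_l^{U_\sigma}$, and by induction $K_{\sigma+1}$ fixes $y_u$. It follows that $\varphi y_u$ is fixed by $U_{\sigma+1}$ and by the lower triangular part of $K_{\sigma+1}$, hence by $K_{\sigma+1}$. This group is normalized by $U_0$, so it fixes $y=\sum u\varphi y_u$.
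\end{proof}

\subsection{Elementary divisors}
Put $S=\Lambda(U_0)\cong\Fp[[X_1,\dots,X_d]]$, with maximal ideal $\n$. The functor $\varphi^*$ is base change along the Frobenius map of $S$. The kernel $\n_\sigma$ of $S\to\Fp[U_0/U_\sigma]$ satisfies $\n^{dp^\sigma}\subset\n_\sigma\subset\n^{p^\sigma}$. Let $M_j$ be the dual of $V_j$, with the transposed action of $S$. Dualizing~\eqref{step} gives
\begin{equation}\label{dualstep}
X_1^{\delta_j}\varphi^*M_j\subset M_{j+1}\subset\varphi^*M_j .
\end{equation}
Let $\mathcal V$ be the valuation ring of the $\n$-adic order on the fraction field of $S$. It is a discrete valuation ring with uniformizer $X_1$. Write
\[
\mathcal V\otimes_SM_j\cong\bigoplus_{i\ge1}\mathcal V/X_1^{c_i(j)}\mathcal V,\qquad c_1(j)\ge c_2(j)\ge\cdots\ge0 .
\]

\begin{lemma}\label{divisors}
There are real numbers $\omega_1\ge\omega_2\ge\cdots\ge0$, only finitely many of them nonzero, such that $\sup_i|c_i(j)-\omega_ip^j|$ is polynomial.
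\end{lemma}

\begin{proof}
A presentation matrix of $\varphi^*M_j$ is obtained from one of $M_j$ by raising the entries to the $p$-th power. So the exponents for $\varphi^*M_j$ are $pc_i(j)$. By~\eqref{dualstep}, there are maps in both directions between $M_{j+1}$ and $\varphi^*M_j$ whose composites are multiplication by $X_1^{\delta_j}$. Hence $|c_i(j+1)-pc_i(j)|\le\delta_j$. Therefore $\omega_i=\lim c_i(j)p^{-j}$ exists, and
\[
|c_i(j)-\omega_ip^j|\le\sum_{l\ge j}\delta_lp^{j-l-1},
\]
which is polynomial.

Suppose that $\omega_r>0$. For large $j$ there is a power $T=p^\sigma$ with $\delta_j\le T\le c_r(j)$. Then $\mathcal V\otimes M_j$ maps onto $(\mathcal V/X_1^T)^r$, and we can choose $r$ elements of $M_j$ mapping to a basis. Since $S\cap X_1^T\mathcal V=\n^T$, they define an injection $(S/\n^T)^r\to M_j/\n^TM_j$. The target is a quotient of $M_j/\n_\sigma M_j$, the dual of $V_j^{U_\sigma}$. Lemma~\ref{invariants} gives $rT^d/d!\le CT^d$, so $r\le Cd!$.
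\end{proof}

\subsection{Traces}
For $\kappa\le s$ and a vector $y$ fixed by $U_s$, put $\Tr_s^\kappa y=\sum_{u\in U_\kappa/U_s}uy$.

\begin{lemma}\label{trace}
There is a constant $t\ge0$ such that, for all large $j$, some $y\in V_j^{U_{j-t}}$ satisfies $\Tr_{j-t}^{\kappa}y\ne0$ with $0\le\kappa=O(\log j)$.
\end{lemma}

\begin{proof}
Let $r$ be the number of nonzero $\omega_i$. Present $M_j$ as the quotient of $S^n$ by the rows of a matrix, where $n=\dim V_j^{U_0}$. By the theory of elementary divisors over $\mathcal V$, this matrix has a minor $\Delta$ of size $n-r$ and order $\rho=\sum_{i>r}c_i(j)$. Lemmas~\ref{invariants} and~\ref{divisors} show that $n$ and $\rho$ are polynomial.

Suppose first that $r=0$. Then $\Delta$ kills $M_j$. So does $\n^{dp^{j+m}}$, because $U_{j+m}$ fixes $V_j$. Hence
\[
\dim V_j\le n\rho\,(dp^{j+m})^{d-1}=o(p^{dj}).
\]
Now $\dim V_{j+1}=p^d\dim V_j-\dim N_j$. Summing gives $\dim V_j=\sum_{l\ge j}p^{d(j-l-1)}\dim N_l$, which is polynomial. So $\varphi^jW$ is fixed by some $U_\sigma$ with $\sigma=O(\log j)$, and $W$ is fixed by $U_{\sigma-j}$. Letting $j$ grow, we see that the whole upper unipotent group fixes $W$. As $W$ is $K$-stable, $\mathrm{SL}_2(F)$ fixes $W$. Then $\tau$ is finite-dimensional, contrary to (S1).

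Thus $r\ge1$. Border $\Delta$ with one further column and with a variable row $x\in S^n$. The resulting determinant is a linear form $S^n\to S$ that takes the value $\pm\Delta$ on a basis vector. On the rows of the presentation it takes values of order at least $c_r(j)$, since these values are zero or minors of size $n-r+1$. Choose $t$ such that $c_r(j)\ge dp^{j-t}$ for large $j$, and put $s=j-t$. We obtain a map $M_j\to S/\n_s$ whose image contains $\Delta$. If $\kappa\geq0$ is least with $p^\kappa>\rho$, its composite with $S/\n_s\to S/\n_\kappa$ is nonzero.

Finally, $V_j^{U_s}\cong\Hom_S(M_j,S/\n_s)$, where $y$ corresponds to $\ell\mapsto\sum_{u\in U_0/U_s}\ell(u^{-1}y)\,u$. Under this identification, reduction modulo $\n_\kappa$ is $\Tr_s^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unbounded}]
Fix $j_0>t$ with $\sum_{l\ge j_0}\delta_lp^{-l-1}\le p^{-t-1}$. For large $j$ take $y$ and $\kappa$ from Lemma~\ref{trace}, and put $s=j-t$ and $n=j-j_0$. Then $\kappa\le n\le s-1$.

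Let $L$ be the kernel of $(\varphi^*)^nV_{j_0}\to V_j$. It is filtered by the modules $(\varphi^*)^{j-l-1}N_l$ for $j_0\le l<j$. For $u\in U_0$, the $l$-th of these is killed by $(u-1)^{\delta_lp^{j-l-1}}$. By the choice of $j_0$, $(u-1)^{p^{s-1}}$ kills $L$. In other words, $U_{s-1}$ acts trivially on $L$.

Lift $y$ to $\tilde y\in(\varphi^*)^nV_{j_0}$. Then $c(u)=(u-1)\tilde y$ defines a homomorphism $c:U_s\to L$. Put $y'=\sum_vv\tilde y$, where $v$ runs over representatives of $U_{s-1}/U_s$. The transfer $U_{s-1}\to U_s$ is $u\mapsto u^{p^d}$. Hence, for $u\in U_{s-1}$,
\[
(u-1)y'=c(u^{p^d})=p^{d-1}c(u^p)=0,
\]
because $d\ge2$. So $y'$ is a $U_{s-1}$-fixed lift of $\Tr_s^{s-1}y$. The vector $\Tr_{s-1}^ny'$ is fixed by $U_n$, and therefore equals $\sum_{u\in U_0/U_n}u\otimes w_u$ with $w_u\in V_{j_0}^{U_0}$. Mapping to $\tau$ and applying $\Tr_n^\kappa$ gives
\[
0\ne\Tr_s^\kappa y=\sum_uu\,\varphi^\kappa\,\mathsf U^{\,n-\kappa}w_u .
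\]
But $V_{j_0}^{U_0}$ is a fixed finite-dimensional space, and $n-\kappa\to\infty$ with $j$. This contradicts (S2).
\end{proof}

\section{Proof of the Main Theorem}

We combine Theorem~\ref{unbounded} with the following statement, whose proof is postponed to Section~6.

\begin{theorem}\label{ideals}
Let $\mathcal G$ be a compact open subgroup of $\PGL_2(F)$. Every nonzero two-sided ideal of $\Lambda(\mathcal G)$ has finite codimension.
\end{theorem}

\subsection{A family of extensions}
Let $\tau$ and $W$ be as in Section~3, and let $\Omega$ be as in Lemma~\ref{omega}. The group
\[
X=\Hom_I(\tau,\Omega)=\varprojlim_j\Hom_I(W_j,\Omega)
\]
is profinite. For $\theta\in X$, let $G_0$ act diagonally on $\Omega\oplus\tau$. Let $G_1$ act by the diagonal action transported through $(\omega,x)\mapsto(\omega+\theta x,x)$. The two actions agree on $I$, so they define an admissible representation of $G$ that is an extension of $\tau$ by $\Omega$. Let $\Pi_\theta$ be its subrepresentation generated by $0\oplus W$.

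For a subrepresentation $\pi\subset\Omega$, let $X(\pi)$ be the set of $\theta\in X$ whose reduction $\bar\theta:\tau\to\Omega/\pi$ can be written as
\begin{equation}\label{coboundary}
\bar\theta=\theta_0-\theta_1,\qquad\theta_i\in\Hom_{G_i}(\tau,\Omega/\pi),\qquad\theta_0(W)=0 .
\end{equation}
Since $\Omega/\pi$ is admissible, the pairs $(\theta_0,\theta_1)$ form a compact group. Hence $X(\pi)$ is a closed subgroup of $X$.

\begin{lemma}\label{graph}
We have $\theta\in X(\Pi_\theta\cap\Omega)$.
\end{lemma}

\begin{proof}
Put $\pi=\Pi_\theta\cap\Omega$. Then $\Pi_\theta/\pi$ is the graph of a linear map $\theta_0:\tau\to\Omega/\pi$ that vanishes on $W$. Stability of the graph under $G_0$ says that $\theta_0$ is $G_0$-equivariant. Stability under $G_1$ says that $\theta_0-\bar\theta$ is $G_1$-equivariant.
\end{proof}

\begin{lemma}\label{reach}
If $X(\pi)$ is open, then for all large $j$ every $G_{j+1}$-map $\eta:E_j\to\Omega$ has image in $\pi$.
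\end{lemma}

\begin{proof}
For large $j$, the group $X(\pi)$ contains every $\theta$ that vanishes on $W_{j-1}$. By injectivity, extend $\eta$ to a $G_{j+1}$-map
\[
\tilde\eta:\Ind_I^{G_{j+1}}(W_j/W_{j-1})\longrightarrow\Omega .
\]
Extend the restriction of $\tilde\eta$ to $W_j/W_{j-1}$ to an $I$-map $\theta:\tau/W_{j-1}\to\Omega$. Write $\bar\theta$ as in~\eqref{coboundary}, and read the index of $\theta_i$ modulo $2$.

We claim that $\theta_i(W_i)=0$ for $0\le i\le j$. This holds for $i=0$. If it holds for some $i<j$, then $\theta_{i+1}(W_i)=0$ because $\bar\theta(W_i)=0$. Equivariance under $G_{i+1}$ then gives $\theta_{i+1}(W_{i+1})=0$.

Thus $\theta_{j+1}$ vanishes on $W_{j-1}$ and equals $\pm\bar\theta$ on $W_j$. So $\tilde\eta$ modulo $\pi$ is, up to sign, the natural map to $W_{j+1}/W_{j-1}$ followed by $\theta_{j+1}$. It therefore vanishes on $E_j$.
\end{proof}

\subsection{Completion of the proof}
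\begin{theorem}\label{main}
Let $F\ne\Qp$ be a finite extension of $\Qp$, and let $\tau$ be a small supersingular representation of $\PGL_2(F)$. Then for some $\theta\in X$ the finitely generated admissible representation $\Pi_\theta$ has infinite length.
\end{theorem}

\begin{proof}
Suppose not. By Lemma~\ref{graph}, $X$ is the union of the closed subgroups $X(\pi)$ with $\pi\subset\Omega$ of finite length. There are countably many such $\pi$, because $\Omega$ is countable. By Baire's theorem, some $X(\pi)$ is open. Let $j_0$ be such that Lemma~\ref{reach} holds for $j\ge j_0$.

For $i=0,1$, let $\mathfrak a_i\subset\Lambda(G_i)$ be the common annihilator of the $E_j$ with $j\ge j_0$ and $j+1\equiv i\pmod2$. The images of the $G_i$-maps from these modules to $C(G_i)$ span the space of their matrix coefficients, whose orthogonal complement is $\mathfrak a_i$. If $\mathfrak a_i=0$, Lemma~\ref{reach} therefore gives $\pi=\Omega$. This is impossible, since $\Omega$ has infinite length.

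By Theorem~\ref{ideals}, both $\mathfrak a_i$ have finite codimension, and so they are open. Hence some $K_m$ acts trivially on all the $E_j$. This contradicts Theorem~\ref{unbounded}.
\end{proof}

Under the hypotheses of the Main Theorem, Theorem~\ref{input} supplies $\tau$. The representation $\Pi_\theta$ is a finite sum of cyclic subrepresentations, so one of them has infinite length. Extending scalars from $\Fp$ to $k$ proves the Main Theorem.

\section{Technical proof of Theorem~\ref{ideals}}

We first reduce to a prime ideal that stays prime in small open subgroups. We then show that such an ideal is stable under multiplication by all locally constant functions.

\subsection{Reduction to a non-splitting prime}
The group $\mathcal G$ has no nontrivial finite normal subgroup, so $\Lambda(\mathcal G)$ is a prime ring~\cite[Theorem~A]{AB2}. A nonzero ideal therefore contains a regular element. For every open uniform subgroup $H$, the quotient by this ideal has rank zero over $\Lambda(H)$, so the ideal meets $\Lambda(H)$ nontrivially. Moreover, a nonzero proper ideal of $\Lambda(H)$ contains a product of nonzero primes. It thus suffices to show that a prime $P\ne\m_H$ of $\Lambda(H)$ is zero.

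Put $A=\Lambda(H)/P$, which is infinite, and let $A_l$ be the image of $\Lambda(H_l)$ in $A$. An ideal $\mathfrak b$ of $A_l$ that is stable under conjugation by $H$ satisfies $\mathfrak bA=A\mathfrak b$. Applying this to the nilradical shows that $A_l$ is semiprime.

\begin{lemma}\label{faithful}
An ideal $\mathfrak b$ of $A_l$ with $\mathfrak by=0$ for some nonzero $y\in A$ lies in a minimal prime of $A_l$.
\end{lemma}

\begin{proof}
Otherwise the intersection $\mathfrak b'$ of the finitely many $H$-conjugates of $\mathfrak b$ lies in no minimal prime, so it is nonzero. But $\mathfrak b'Ay=A\mathfrak b'y=0$, and $A$ is prime.
\end{proof}

\begin{lemma}\label{nonsplit}
It suffices to treat the case in which every $A_l$ is prime.
\end{lemma}

\begin{proof}
Let $\mathfrak q_1,\dots,\mathfrak q_r$ be the minimal primes of $A_l$, and put $\mathfrak c_i=\bigcap_{j\ne i}\mathfrak q_j\ne0$. An element of $\mathfrak c_iA\cap\sum_{j\ne i}\mathfrak c_jA$ is killed by $\mathfrak q_i+\mathfrak c_i$, so it is zero by Lemma~\ref{faithful}. Hence $r$ is at most the uniform dimension of $A$. Choose $n$ with $p^n$ at least this dimension. Then, for every $l$, the group $H_n$ fixes each minimal prime of $A_l$.

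Let $Q$ be a minimal prime of $A_n$; it kills a nonzero element of $A$. For $l\ge n$, Lemma~\ref{faithful} shows that $Q\cap A_l$ lies in a minimal prime of $A_l$. On the other hand, the $\mathfrak q_iA_n$ are two-sided ideals with product zero, so $Q$ contains some $\mathfrak q_i$. Thus $Q\cap A_l=\mathfrak q_i$ is prime. Also $Q$ is not the maximal ideal of $A_n$, because $\m_{H_n}A=A\m_{H_n}$ is a nonzero ideal of the prime ring $A$.

Replace $H$ by $H_n$ and $P$ by the preimage of $Q$. If this preimage is zero, then $P\cap\Lambda(H_n)=0$, and $P=0$ by the first paragraph of this subsection.
\end{proof}

From now on every $A_l$ is prime.

\subsection{Asymptotic degrees}
For $a\in A$ put $\deg a=\sup\{n:a\in\m_H^nA\}$. For a sequence $(a_s)$ in $A$ put
\[
\nu(a_s)=\liminf_{s\to\infty}p^{-s}\deg a_s\in[0,\infty].
\]

\begin{lemma}\label{cancel}
Let $J\subset A$ be a nonzero $A_l$-subbimodule, and let $a_s\in A_l$ for large $s$. If $\nu(a_sy)\ge\mu$ for all $y\in J$, then $\nu(a_s)\ge\mu$.
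\end{lemma}

\begin{proof}
Let $y_1,\dots,y_r$ generate $J$ as a right $A_l$-module. By Lemma~\ref{faithful}, the left annihilator of $J$ in $A_l$ is zero. So $a\mapsto(ay_i)_i$ embeds $A_l$ in $A^r$ as a left $\Lambda(H_l)$-module. The Artin--Rees lemma and~\eqref{powers} give $\deg a\ge\min_i\deg(ay_i)-O(1)$ for $a\in A_l$.
\end{proof}

Let $\h$ be the $\Zp$-Lie algebra of $H$, so that $H_s=\exp(p^s\h)$. Let $B=\Fp[\h]$ be the group algebra of its additive group. For $b=\sum b_Y[Y]\in B$ put
\[
b_s=\sum b_Y\exp(p^sY)\in A_s,\qquad\nu(b)=\nu(b_s).
\]
We have $\exp(p^sY)\exp(p^sY')\equiv\exp(p^s(Y+Y'))$ modulo $H_{2s}$. Therefore $(bb')_s-b_sb'_s$ has degree at least $p^{2s}$. Also $(b^p)_s=b_{s+1}$. It follows that
\[
\nu(b+b')\ge\min(\nu(b),\nu(b')),\quad\nu(bb')\ge\nu(b)+\nu(b'),\quad\nu(b^p)=p\nu(b).
\]
Hence the commutative graded ring
\[
\gr B=\bigoplus_{0\le\lambda<\infty}\{\nu\ge\lambda\}/\{\nu>\lambda\}
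\]
has no nonzero homogeneous nilpotent elements.

\begin{lemma}\label{finite}
If $L$ is an open normal subgroup of $H$, there are $Z\in\h$ and $g\in L$ with $\nu([Z-\Ad(g)Z]-1)<\infty$.
\end{lemma}

\begin{proof}
The $Y$ with $\nu([Y]-1)=\infty$ form a subgroup of $\h$. If the lemma fails, this subgroup contains the nonzero $H$-stable $\Zp$-module $\sum_{g\in L}(1-\Ad g)\h$. Since $\mathfrak{sl}_2(F)$ is simple over $\Qp$, it contains some $p^t\h$. For large $s$, put $n=p^{s+t}(D+1)$, where $D=\dim H$. Then~\eqref{powers} gives
\[
\m_H^nA\subset\m_{H_{s+t}}A\subset\m_H^{n+1}A .
\]
By Nakayama's lemma $\m_H^nA=0$, although $A$ is infinite.
\end{proof}

\subsection{Multiplication by functions}
Regard $\Lambda(H)$ as the space of measures on $H$, which can be multiplied by functions. The set
\[
\mathscr F=\{f\in C(H):fP\subset P\}
\]
is a unital subalgebra stable under left and right translation. So $\mathscr F=C(H/L)$ for a closed normal subgroup $L$. Since $H$ is torsion-free with simple Lie algebra, $L$ is trivial or open.

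If $L$ is trivial, then $fx\in P\subset\m_H$ for all $x\in P$ and $f\in C(H)$. Thus every $f$ has integral zero against $x$, and $P=0$. It remains to exclude the case that $L$ is open. Assume this, and put $P_L=1_LP=P\cap\Lambda(L)$.

\smallskip
\noindent\emph{Step 1: an approximate identity.}
Choose $Z$ and $g$ as in Lemma~\ref{finite}. Choose $l$ with $H_l\subset L$, $g\notin H_l$ and $p^l>\nu([Z-\Ad(g)Z]-1)$. Let $c$ run over representatives of $L/H_l$, including $1$ and $g$, and put
\[
Y_c=Z-\Ad(c)Z,\qquad b_c=[Y_c]-1 .
\]
Let $h_s=\exp(p^sZ)$ with $s\ge l$. For $\gamma\in cH_l$ we have $\Ad(\gamma)Z\equiv\Ad(c)Z$ modulo $p^l\h$, and hence
\[
h_s\gamma h_s^{-1}=\exp(p^sZ)\exp(-p^s\Ad(\gamma)Z)\,\gamma\equiv\exp(p^sY_c)\,\gamma\pmod{H_{s+l}} .
\]
For $x\in P_L$ the element $h_sxh_s^{-1}-x$ vanishes in $A$. Therefore
\begin{equation}\label{identity}
\nu\Bigl(\sum_c(b_c)_s\cdot(1_{cH_l}x)\Bigr)\ge p^l>\min_c\nu(b_c)\qquad(x\in P_L).
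\end{equation}

\smallskip
\noindent\emph{Step 2: symbols.}
Let $\overline C$ be $C(L/H_l)$ modulo the constants. Call a homogeneous element $\sum_i\beta_i\otimes f_i$ of degree $\lambda$ in $\gr B\otimes\overline C$ a \emph{symbol} if, for lifts $b_i\in B$ of the $\beta_i$, there is $\mu>\lambda$ with
\[
\nu\Bigl(\sum_i(b_i)_s\cdot(f_ix)\Bigr)\ge\mu\qquad(x\in P_L).
\]
This does not depend on the lifts or on the expression of the tensor. Symbols of a given degree form a group. Symbols are stable under multiplication by homogeneous elements of $\gr B$. Replacing $s$ by $s+1$ shows that they are also stable under $\sum\beta_i\otimes f_i\mapsto\sum\beta_i^p\otimes f_i$. Since $b_c=0$ for $c=1$, the inequality~\eqref{identity} provides a nonzero symbol.

\smallskip
\noindent\emph{Step 3: elimination.}
Choose a nonzero symbol $\xi=\sum_{i=1}^r\beta_i\otimes f_i$ with $r$ minimal. Then the $\beta_i$ are nonzero and the $f_i$ are linearly independent. Suppose that $r\ge2$. The symbol $\sum_i(\beta_i^p-\beta_1^{p-1}\beta_i)\otimes f_i$ has fewer terms, so it vanishes. In particular,
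\[
\prod_{a\in\Fp}(\beta_2-a\beta_1)=0 .
\]
Multiply $\beta_1$ by these factors one at a time, and let $\zeta$ be the last nonzero product. Then $\zeta\beta_2=a\zeta\beta_1$ for some $a\in\Fp$. Also $\zeta\beta_1\ne0$, since it divides $\zeta^2$. Hence
\[
\zeta\xi=\zeta\beta_1\otimes(f_1+af_2)+\sum_{i>2}\zeta\beta_i\otimes f_i
\]
is a nonzero symbol with fewer terms, a contradiction.

So $r=1$. We obtain $b\in B$, a nonconstant $f\in C(L/H_l)$ and $\mu>\nu(b)$ such that $\nu(b_s\cdot(fx))\ge\mu$ for all $x\in P_L$. The image of $fP_L$ in $A$ is an $A_l$-subbimodule, and Lemma~\ref{cancel} forces it to be zero. Thus $f$, extended by zero to $H$, lies in $\mathscr F=C(H/L)$. This is absurd, because $f$ is not constant on $L$. Theorem~\ref{ideals} follows. \qed

\section{Split reductive groups}

We finish by transferring the example to groups of higher rank. The only point needing an argument is finite generation.

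\begin{theorem}
Let $F$ and $k$ be as in the Main Theorem, and let $\mathbf G$ be a split connected reductive group over $F$ that is not a torus. Then $\mathbf G(F)$ has an admissible smooth representation over $k$ that is generated by one vector and has infinite length.
\end{theorem}

\begin{proof}
Let $P=MN$ be a parabolic subgroup of $\mathbf G(F)$ whose Levi factor has semisimple rank one, and let $\bar N$ be the opposite unipotent radical. The adjoint map $M\to\PGL_2(F)$ is open, with image of finite index. So the representation in the Main Theorem pulls back to a finitely generated admissible representation $\sigma$ of $M$ of infinite length, on which the center of $M$ acts trivially. Parabolic induction is exact, faithful and preserves admissibility. Hence $\Pi=\Ind_P^{\mathbf G(F)}\sigma$ is admissible and has infinite length.

The functions in $\Pi$ supported in the big cell form the space $C_c^\infty(\bar N)\otimes\sigma$. They generate $\Pi$, because the translates of the big cell cover $P\backslash\mathbf G(F)$. Let $v_1,\dots,v_n$ generate $\sigma$, and let $\bar N_0\subset\bar N$ be a compact open subgroup. An element $m\in M$ sends $1_{\bar N_0}\otimes v_i$ to $1_{m\bar N_0m^{-1}}\otimes mv_i$. The center of $M$ shrinks the support arbitrarily without changing $mv_i$, and $\bar N$ translates it. Thus the $1_{\bar N_0}\otimes v_i$ generate $\Pi$, and one of them generates a subrepresentation of infinite length.
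\end{proof}

\begin{thebibliography}{BHHMS2}
\bibitem[AHHV]{AHHV} N. Abe, G. Henniart, F. Herzig and M.-F. Vign\'eras, \emph{Questions on mod $p$ representations of reductive $p$-adic groups}, arXiv:1703.02063.
\bibitem[Ar]{Ar} K. Ardakov, \emph{Prime ideals in nilpotent Iwasawa algebras}, Invent. Math. \textbf{190} (2012).
\bibitem[AB1]{AB1} K. Ardakov and K. A. Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Vol. Coates (2006).
\bibitem[AB2]{AB2} K. Ardakov and K. A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).
\bibitem[AWZ]{AWZ} K. Ardakov, F. Wei and J. J. Zhang, \emph{Reflexive ideals in Iwasawa algebras}, Adv. Math. \textbf{218} (2008).
\bibitem[BL]{BL} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. \textbf{75} (1994).
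\bibitem[Br]{Br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Qp)$. I}, Compositio Math. \textbf{138} (2003).
\bibitem[BHHMS1]{BHHMS1} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. \textbf{234} (2023).
\bibitem[BHHMS2]{BHHMS2} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, arXiv:2102.06188.
\bibitem[BP]{BP} C. Breuil and V. Pa\v sk\=unas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. \textbf{216} (2012).
\bibitem[DDMS]{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.
\bibitem[Em]{Em} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010).
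\bibitem[GK]{GK} T. Gee and M. Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi \textbf{2} (2014).
\bibitem[Hu]{Hu} Y. Hu, \emph{Diagrammes canoniques et repr\'esentations modulo $p$ de $\GL_2(F)$}, J. Inst. Math. Jussieu \textbf{11} (2012).
\bibitem[Le]{Le} D. Le, \emph{On some nonadmissible smooth irreducible representations for $\GL_2$}, Math. Res. Lett. \textbf{26} (2019).
\bibitem[Pa1]{Pa1} V. Pa\v sk\=unas, \emph{Coefficient systems and supersingular representations of $\GL_2(F)$}, M\'em. Soc. Math. Fr. \textbf{99} (2004).
\bibitem[Pa2]{Pa2} V. Pa\v sk\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES \textbf{118} (2013).
\bibitem[Sc]{Sc} B. Schraen, \emph{Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\GL_2(F)$}, J. Reine Angew. Math. \textbf{704} (2015).
\bibitem[Se]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.
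\bibitem[Wu]{Wu} Z. Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, Manuscripta Math. \textbf{165} (2021).
\end{thebibliography}
\end{document}
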